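\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\del}{\delta}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ah}{\mathbf{a}_{\rm hom}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Integer valued gradient fields]{Convergence to the homogenized limit of integer valued gradient fields in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

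\begin{document}

\begin{abstract}
This paper studies integer valued height functions on $\Z^2$ with a nearest neighbor gradient interaction. We prove that at high temperature the height function converges to a Gaussian free field. The result holds for every potential whose second difference lies between two positive constants, for every slope, and in every bounded Lipschitz domain. The potential need not be close to a quadratic one. This extends the Naddaf-Spencer theorem to integer heights, and the theorem of Bauerschmidt, Park and Rodriguez beyond the discrete Gaussian model. The proof shows that the generating function of the heights is exactly the partition function of a real valued field with a uniformly convex Hamiltonian, to which parabolic homogenization applies.
\end{abstract}

\maketitle

\section{Introduction.}
In this paper we determine the large scale behavior of random surfaces $h:\Z^2\to\Z$ with distribution
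\begin{equation}\label{A1}
\exp\Big[-\sum_e W(\na h(e))\Big]\Big/{\rm normalization},\qquad h=b\ \text{ on } Q^c.
\end{equation}
Here $Q\subset\Z^2$ is finite and $b$ is a prescribed boundary condition. The sum is over the edges $e=(x,x+\mathbf e_i)$ which meet $Q$, and $\na h(e)=h(x+\mathbf e_i)-h(x)$. We identify functions on edges with $\R^2$ valued functions on $\Z^2$. The $\ell^2$ inner product is $[\cdot,\cdot]$, the adjoint of $\na$ is $\na^*$, and $G_Q$ is the inverse of $\na^*\na$ on $Q$ with zero boundary condition. We assume that for some $\beta>0$ and $\kappa\ge1$,
\begin{equation}\label{B1}
\beta\ \le\ W(n+1)-2W(n)+W(n-1)\ \le\ \kappa\beta,\qquad n\in\Z.
\end{equation}
Thus $\beta$ is an inverse temperature. For large $\beta$ and flat boundary data the surface is rigid. For small $\beta$ one expects it to be rough, and to converge to a Gaussian free field whatever the potential may be (see \cite{sh}).

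For \emph{real} valued fields with a uniformly convex potential this is a theorem of Naddaf and Spencer \cite{ns}. It was extended to nonzero slopes in \cite{gos} and to bounded domains in \cite{mi}, and there are recent results for nonconvex potentials in \cite{bcs}. The proofs express correlations through a divergence form equation with random coefficients. Conlon and Fahim \cite{cf1,cf2} obtained such an equation from the Malliavin derivative of the Langevin dynamics, and used it to prove pointwise asymptotics of the two point function. None of this applies directly to (\ref{A1}), because the restriction to integers destroys log concavity.

For \emph{integer} valued fields, Fr\"ohlich and Spencer \cite{fsp} proved roughness at high temperature for the discrete Gaussian, solid-on-solid and dual XY models. Other proofs and extensions are given in \cite{ahps,la,os}. These results do not identify a scaling limit. Convergence to the free field is known for certain models with an integrable structure and their perturbations \cite{dklm,gmt,ke}. The closest earlier result is that of Bauerschmidt, Park and Rodriguez \cite{bpr}, refined in \cite{pa}. They prove convergence for \emph{quadratic} $W$ at high temperature and zero slope, on tori and in an infinite volume limit of tori. Their renormalization group is an expansion about a Gaussian measure. To our knowledge the general case of (\ref{B1}) has remained open.

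Let $D\subset\R^2$ be a bounded Lipschitz domain and $Q_N=\Z^2\cap ND$. We say that boundary conditions $b_N$ have slope $u\in\R^2$ if
\begin{equation}\label{C1}
\sup_N\ \sup_{x\notin Q_N}|b_N(x)-u\cdot x|\ <\ \infty .
\end{equation}
For $f\in C(\overline D)$ let $J_N(x)=N^{-2}f(x/N)$, $x\in Q_N$. For a symmetric positive definite matrix $\ah$ let
\begin{equation}\label{D1}
\sigma^2(f)\ =\ \int_D f\,(-\na\cdot\ah\na)^{-1}f\ dx,
\end{equation}
where the inverse is taken with zero boundary condition on $D$. We denote expectation in the surface measure by $\langle\cdot\rangle$.

\begin{theorem}\label{T1}
For every $\kappa\ge1$ there is $\beta_0>0$ such that the following holds whenever $W$ satisfies (\ref{B1}) with $\beta\le\beta_0$. For each $u\in\R^2$ there is a matrix $\ah$, depending only on $W$ and $u$, such that for all $D$ and $f$ as above, and all integer valued $b_N$ of slope $u$, the measure (\ref{A1}) on $Q_N$ satisfies
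\begin{equation}\label{E1}
\lim_{N\to\infty}\big\langle\exp\,[J_N,h-\langle h\rangle]\big\rangle\ =\ \exp\big(\sigma^2(f)/2\big).
\end{equation}
If $W$ is even and $u=0$ then $\ah$ is a multiple of the identity. Furthermore, for every finite $Q$, every integer valued $b$ and every $v:Q\to\R$,
\begin{equation}\label{F1}
\frac1{2\kappa\beta}\,[v,G_Qv]\ \le\ \Var[v,h]\ \le\ \frac2\beta\,[v,G_Qv].
\end{equation}
\end{theorem}

\begin{remark}
Since $f$ is arbitrary, (\ref{E1}) says that the smeared heights converge jointly, in law and with all moments, to those of the free field with covariance (\ref{D1}). The theorem covers $W(n)=V(\sqrt\beta\,n)$ for any $V$ with $1\le V''\le\kappa$. In this example the natural reference field is not close to Gaussian, however small $\beta$ is.
\end{remark}

We deduce Theorem \ref{T1} from a more general result. Let $V_0$ be a $C^2$ function and $V$ a Borel function on $\R$, and let $\rho$ be a Borel measure on $\R$. We assume that
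\begin{equation}\label{G1}
0<\la\le V_0''\le\La,\qquad |V-V_0|\le\ve,\qquad \rho\ \text{has period }\ve,\qquad\rho([0,\ve))=\ve .
\end{equation}
For fields $\phi$ equal to $b$ on $Q^c$ and sources $J:Q\to\R$ put
\begin{equation}\label{H1}
Z(J)\ =\ \int\exp\Big[\,[J,\phi]-\sum_eV(\na\phi(e))\Big]\prod_{x\in Q}\rho(d\phi(x)).
\end{equation}
We write $\langle\cdot\rangle_J$ and $\Var_J$ for the corresponding probability measure, and omit the subscript when $J=0$.

\begin{theorem}\label{T2}
There is $\ve_0>0$, depending only on $\la,\La$, such that the following holds under (\ref{G1}) with $\ve\le\ve_0$. For each $u\in\R^2$ there is a matrix $\ah$, depending only on $V,\rho,u$, such that (\ref{E1}) holds with $\phi$ in place of $h$, for all $D$, all $f$ and all $b_N$ of slope $u$. If $V$ is even and $u=0$ then $\ah$ is a multiple of the identity.
\end{theorem}

\begin{theorem}\label{T3}
Under the assumptions of Theorem \ref{T2}, for all $Q,b,J$ and $v:Q\to\R$,
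\[
\frac1{2\La}\,[v,G_Qv]\ \le\ \Var_J[v,\phi]\ \le\ \frac2\la\,[v,G_Qv].
\]
\end{theorem}

\begin{remark}
Both bounds in (\ref{B1}) are used, so the solid-on-solid and dual XY models are not covered. We do not reach the roughening temperature, and we prove no rate of convergence.
\end{remark}

The main step is Lemma \ref{L31}, an exact representation of $Z(J)$ by a uniformly convex Hamiltonian. It is proved by a renormalization in which the reference measure is allowed to be \emph{any} uniformly convex gradient measure. At each scale, the leading part of the perturbation which depends only on $\na\phi$ is moved into the reference measure in its entirety. Every estimate is then a supremum bound, and there is no large field problem. The price is that the final measure is not Gaussian, and its limit has to be found by homogenization.

Several ingredients come from earlier work. The use of spin waves on many scales to suppress isolated charges is due to Fr\"ohlich and Spencer \cite{fsp}. We use real spin waves, and a convolution argument on the circle in the manner of Dobrushin and Shlosman \cite{ds}. The polymer representation and the extraction of local terms follow Brydges and Yau \cite{by}. Integration over one sublattice was used for gradient models by Cotar and Deuschel \cite{cd}. Dario and Wu \cite{dw} combined a convex representation with homogenization for the Villain model in dimension $d\ge3$. Our homogenization argument in \S2 adapts the Malliavin calculus and Neumann series of \cite{cf1,cf2}, and the coupling of Langevin dynamics in \cite{ad,fs}.

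The discussion in \cite{cf2} ends with the lattice dipole gas, where $V(s)=s^2/2+a\cos s$ and $\rho$ is Lebesgue measure. Taking $\rho(ds)$ proportional to $\exp[z\cos(2\pi s/\ve)]\,ds$ adds free Coulomb charges of activity $z$ at low temperature. Theorems \ref{T2} and \ref{T3} apply to this gas for every $|a|<1$ and every real $z$, with $\ve_0$ independent of $z$.

\section{Homogenization of a Convex Hamiltonian with Long Range Interaction}
Distances in $\Z^2$ are measured in the maximum norm, and $B_r(x)$ is the closed ball. Constants $C,c$ depend only on $\la,\La$ unless we say otherwise. For $v:Q\to\R$ put
\[
\|v\|_{-1}\ =\ [v,G_Qv]^{1/2}\ =\ \sup\{[v,w]:\ w=0\text{ on }Q^c,\ \|\na w\|_2\le1\}.
\]
Then $\|v\|_2\le3\|v\|_{-1}$ and $\|\na^*F\|_{-1}\le\|F\|_2$. On $Q_N$ we have $\|v\|_{-1}\le C(D)N\|v\|_2$. For a $C^2$ function $F$ of the variables $\phi(x),J(x)$, $x\in Q$, define
\begin{equation}\label{A2}
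\|F\|\ =\ \sup|F|+\sum_\alpha\sup|\pa_\alpha F|+\frac12\sum_{\alpha,\alpha'}\sup|\pa_\alpha\pa_{\alpha'}F|,
\end{equation}
where $\alpha,\alpha'$ run over all these variables. This norm satisfies $\|FG\|\le\|F\|\,\|G\|$. Given a large number $r_0$, we set
\[
r_{k+1}=r_k^{3/2},\qquad R_k=r_{k+1}/4,\qquad\del_k=r_k^{-20}.
\]
We consider Hamiltonians $H=H_0+U$, where
\begin{equation}\label{B2}
H_0(\phi,J)=\sum_eV_0(\na\phi(e))-[J,\phi],\qquad U(\phi,J)=\sum_{k\ge0}\sum_{x\in Q}U_{k,x}(\phi,J).
\end{equation}
The $U_{k,x}$ depend on $Q$, on $b$, and on a parity $\theta\in\Z/2\Z$.

\begin{hypothesis}\label{H}
(i) $U_{k,x}$ depends only on the variables in $B_{r_k}(x)$, and $\|U_{k,x}\|\le\del_k$.

(ii) There are functions $U^\theta_k$, independent of $Q$ and $b$, and unchanged when a constant is added to $\phi$, such that
\[
U_{k,x}(\phi,J)=U_k^{\theta+x_1+x_2}\big(\phi(x+\cdot),J(x+\cdot)\big)\qquad\text{if }\dist(x,Q^c)>R_k.
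\]
\end{hypothesis}

\begin{lem}\label{L21}
Assume Hypothesis \ref{H}. There is $\eta\le C/r_0$ such that, for $w,w',v$ supported in $Q$,
\begin{gather*}
|d^2_\phi U(w,w')|\le\eta\|\na w\|_2\|\na w'\|_2,\qquad|d_\phi d_JU(w,v)|\le\eta\|\na w\|_2\|v\|_2,\\
|d_J^2U(v,v)|\le\eta\|v\|_2^2 .
\end{gather*}
The terms with a given $k$ contribute at most $C/r_k$ to $\eta$.
\end{lem}
\begin{proof}
Let $|w|_{k,x}^2=r_{k+1}\sum_{e\subset B_{r_{k+1}}(x)}|\na w(e)|^2$. If $\dist(x,Q^c)>R_k$, we may replace $w$ by $w-w(x)$ in any derivative of $U_{k,x}$. Otherwise $w$ vanishes somewhere in $B_{R_k}(x)$. In both cases, summing along a path of length at most $r_{k+1}$ bounds the relevant function on $B_{r_k}(x)$ by $|w|_{k,x}$. Hence
\begin{equation}\label{C2}
|d_\phi U_{k,x}(w)|\le\del_k|w|_{k,x},\qquad|d^2_\phi U_{k,x}(w,w')|\le2\del_k|w|_{k,x}|w'|_{k,x}.
\end{equation}
The same bounds hold for derivatives in $J$, with $\max_{B_{r_k}(x)}|v|$ in place of $|w|_{k,x}$. Now use $\sum_x|w|_{k,x}^2\le Cr_{k+1}^3\|\na w\|_2^2$ and the Schwarz inequality.
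\end{proof}

We take $r_0$ so large that $\eta\le\la/2$. Then $H$ is uniformly convex in $\phi$:
\begin{equation}\label{D2}
(\la-\eta)\|\na w\|_2^2\ \le\ d_\phi^2H(w,w)\ \le\ (\La+\eta)\|\na w\|_2^2 .
\end{equation}

\begin{proposition}\label{P}
Assume Hypothesis \ref{H} with $r_0$ large, depending only on $\la,\La$. For each $u$ there is a symmetric positive definite matrix $\ah$ with the following property. Let $D,f$ be arbitrary, let $b_N$ have slope $u$, and let $\phi$ have density proportional to $e^{-H(\phi,0)}$ on $Q_N$. Then for either value of $\theta$, the variable $[J_N,\phi]$ minus its mean converges in law to a centered Gaussian with variance (\ref{D1}).
\end{proposition}

The rest of this section proves the proposition. The interaction is not ferromagnetic, so we use only energy estimates. Here $C$ may also depend on $D,u,f$ and the bound (\ref{C1}).

For a function $\xi$ on edges, let $\phi^{\xi,x}(y)$ be the integral of $\xi$ from $x$ to $x+y$, taken first horizontally and then vertically. Define the infinite volume flux
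\[
\cV(\xi)(e)\ =\ V_0'(\xi(e))+\sum_{k\ge0}\sum_{x\in\Z^2}\frac{\pa}{\pa\xi(e)}U_k^{\theta+x_1+x_2}(\phi^{\xi,x},0).
\]
Let $\ba(\xi;e,e')=\pa\cV(\xi)(e)/\pa\xi(e')$. Each entry is a uniform limit of continuous functions of finitely many $\xi(e'')$. For edges $e,e'$ based at $x,x'$ we have
\begin{equation}\label{E2}
\big|\ba(\xi;e,e')-V_0''(\xi(e))1_{e=e'}\big|\le\omega(x-x'),\qquad\sum_z(1+|z|)\,\omega(z)\le\la/4.
\end{equation}
Indeed one may take $\omega(z)=C\sum_kr_k^2\del_k1_{|z|\le2r_k}$, with $r_0$ large.

Let $(\Om,\mathcal F,P)$ carry independent two sided Brownian motions $B(x,\cdot)$, $x\in\Z^2$, and an independent uniformly distributed parity $\theta$. Expectation on $\Om$ is denoted by $\E$. The operator $\tau_{x,t}$ translates the increments of $B$ and adds $x_1+x_2$ to $\theta$. The spatial translations are ergodic, being the product of an ergodic action and a mixing one. We identify a random variable $F$ with the stationary field $F(x,t)=F\circ\tau_{x,t}$. Then $\na,\na^*$ and the skew-adjoint time derivative $\pa$ act on $L^2(\Om)$. Put $\mathcal H(\Om)=L^2(\Om,\R^2)$.

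\begin{lem}\label{L22}
Let $\mathcal A:\mathcal H(\Om)\to\mathcal H(\Om)$ be a map such that $\mathcal B=I-\mathcal A/\La$ is a strict contraction. Let $\xi^0_\mu$ converge in $\mathcal H(\Om)$ as $\mu\to0$. Then for each sign and each $\mu>0$ there is $\varphi_\mu\in L^2(\Om)$ with
\[
(\mu\pm\pa)\varphi_\mu+\na^*\mathcal A(\xi_\mu^0+\na\varphi_\mu)\ =\ \La\na^*\xi^0_\mu .
\]
As $\mu\to0$, the field $\na\varphi_\mu$ converges in $\mathcal H(\Om)$ and $\mu\E\varphi_\mu^2\to0$.
\end{lem}
\begin{proof}
Let $S_\mu=\La(\mu\pm\pa+\La\na^*\na)^{-1}\na^*$ and $T_\mu=\na S_\mu$. In the spectral representation of the translations, $\na$ is multiplication by a vector $k$ and $\pa$ is multiplication by an imaginary number. So $T_\mu$ has norm at most $1$, and it converges strongly as $\mu\to0$ by dominated convergence. The symbol of $\sqrt\mu\,S_\mu$ is bounded by $\sqrt\mu\,\La|k|/(\mu+\La|k|^2)$. Hence these operators are uniformly bounded and tend strongly to $0$.

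The equation $\xi=\xi_\mu^0+T_\mu\mathcal B\xi$ has a unique solution $\xi_\mu$. It converges as $\mu\to0$, because the contraction constant does not depend on $\mu$. Take $\varphi_\mu=S_\mu\mathcal B\xi_\mu$.
\end{proof}

From now on $\mu=N^{-2}$. We apply Lemma \ref{L22} twice, and in both cases (\ref{E2}) gives the contraction property.

First let $\psi_\mu$ be the stationary solution of $d\psi=-(\mu+\La\na^*\na)\psi\,dt+\sqrt2\,dB$. The Fourier transform shows that $\E\psi_\mu^2=O(|\log\mu|)$ and that $\na\psi_\mu$ converges in $\mathcal H(\Om)$. Take $\mathcal A=\cV$, $\xi_\mu^0=u+\na\psi_\mu$ and the plus sign. Then $\phi_\mu=\psi_\mu+\varphi_\mu$ and $\xi_\mu=u+\na\phi_\mu$ satisfy
\begin{equation}\label{F2}
d\phi_\mu=-\big(\mu\phi_\mu+\na^*\cV(\xi_\mu)\big)dt+\sqrt2\,dB,\qquad\mu\E\phi_\mu^2\to0,\qquad\xi_\mu\to\xi\ \text{ in }\mathcal H(\Om).
\end{equation}
The process $\phi_\mu$ is adapted, since $S_\mu$ is an integral over the past.

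Next let $\mathcal A$ be the linear operator with kernel $\ba(\xi)$, where $\xi$ is the limit in (\ref{F2}). Take $\xi^0_\mu=\mathbf e_i$ and the minus sign. In the reversed time $s=-t$ we get correctors $\varphi_i$, depending on $N$, with
\begin{equation}\label{G2}
(\mu+\pa_s)\varphi_i+\na^*F_i=0,\qquad\Psi_i=\mathbf e_i+\na\varphi_i,\qquad F_i=\ba(\xi)\Psi_i .
\end{equation}
Here $\mu\E\varphi_i^2\to0$, and $\Psi_i,F_i$ converge in $\mathcal H(\Om)$. We define $\ah$ to be the symmetric part of the matrix with columns $\lim\E F_i$.

To see that $\ah$ is positive, let $\varphi=\sum q_i\varphi_i$ and $\Psi=\sum q_i\Psi_i$. By (\ref{G2}), $\E[\na\varphi\cdot\ba\Psi]=-\mu\E\varphi^2\to0$. Hence $q\cdot\ah q=\lim\E[\Psi\cdot\ba\Psi]\ge\la|q|^2/2$.

\begin{lem}\label{L23}
Suppose that $F^N\to F$ in $L^2(\Om)$ and $g\in C_c^\infty(\R^2)$. Then on $Q_N$,
\[
\limsup_{N\to\infty}\E\big\|N^{-2}g(\cdot/N)F^N(\cdot,0)\big\|_{-1}^2\ \le\ (\E F)^2\|g\|^2_{H^{-1}(D)},
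\]
where $H^{-1}(D)$ is dual to $H^1_0(D)$ with the norm $\|\na w\|_{L^2}$.
\end{lem}
\begin{proof}
Since $\|v\|_{-1}\le CN\|v\|_2$, the left side is continuous under approximation of $F^N$ in $L^2(\Om)$. By ergodicity we may therefore assume that $F^N=\E F+\na^*G$ with $G\in\mathcal H(\Om)$. Summation by parts shows that $\na^*G$ contributes $O(N^{-1})$ to the norm.

For the constant term, let $w_N$ be supported in $Q_N$ with $\|\na w_N\|_2\le1$. The rescaled piecewise linear interpolants of $w_N$ have Dirichlet integral at most $1$. Each weak limit in $H^1(\R^2)$ vanishes outside $\overline D$, and so lies in $H^1_0(D)$ because $D$ is Lipschitz. The claim follows.
\end{proof}

Write $H^N=H(\cdot,0)$ for the Hamiltonian on $Q_N$. By (\ref{D2}) the Langevin equation
\[
d\phi^N=-d_\phi H^N(\phi^N)\,dt+\sqrt2\,dB\ \text{ in }Q_N,\qquad\phi^N=b_N\ \text{ on }Q_N^c,
\]
has a unique stationary solution, which is an adapted function of $(\theta,B)$. Given $\theta$, its marginal is the measure in Proposition \ref{P}. Let $\mathcal E_N$ be the set of edges which meet $Q_N$.

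\begin{lem}\label{L24}
$N^{-2}\sum_{e\in\mathcal E_N}\E|\na\phi^N(e,t)-\xi(e,t)|^2\to0$, and the sum does not depend on $t$.
\end{lem}
\begin{proof}
Let $\gamma>0$. Choose $\zeta_0\in C_c^\infty(D)$ with $0\le\zeta_0\le1$, equal to $1$ in $D$ outside a neighborhood of $\pa D$ of area $\gamma$. Below $C$ does not depend on $\zeta_0$. Put $\zeta=\zeta_0(\cdot/N)$. Let $\tilde\phi=u\cdot x+\zeta\phi_\mu$ on $Q_N$ and $\tilde\phi=b_N$ elsewhere. By (\ref{C1}) and (\ref{F2}), for each fixed $z\in\Z^2$,
\begin{equation}\label{H2}
\limsup_{N\to\infty}N^{-2}\sum_{e\in\mathcal E_N+z}\E|\na\tilde\phi(e)-\xi_\mu(e)|^2\ \le\ C\gamma .
\end{equation}
The normalized sum is also bounded uniformly in $z$ and $N$.

Let $F=\cV(\xi_\mu)-\E\cV(\xi_\mu)$. The difference $w=\phi^N-\tilde\phi$ is stationary in time, and in $Q_N$ it satisfies
\begin{gather*}
dw=-\big(d_\phi H^N(\phi^N)-d_\phi H^N(\tilde\phi)+\cR\big)dt+\sqrt2(1-\zeta)\,dB,\\
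\cR=d_\phi H^N(\tilde\phi)-\zeta\na^*F-\mu\zeta\phi_\mu .
\end{gather*}
It\^o's formula for $\|w\|_2^2$ and (\ref{D2}) give
\[
\E\|\na w\|_2^2\le C\,\E\|\cR\|_{-1}^2+C\sum_{x\in Q_N}(1-\zeta(x))^2 .
\]
We decompose $\cR$ into five terms,
\begin{multline*}
\cR=\big\{d_\phi H^N(\tilde\phi)-\na^*\cV(\na\tilde\phi)\big\}+\na^*\big\{\cV(\na\tilde\phi)-\cV(\xi_\mu)\big\}\\
+\na^*\{(1-\zeta)F\}+\big\{\na^*(\zeta F)-\zeta\na^*F\big\}-\mu\zeta\phi_\mu .
\end{multline*}
The first term involves only those pairs $(k,x)$ for which $x$ is within $R_k$ of both $Q_N$ and $Q_N^c$. For each $k$ there are at most $CNR_k^2$ such $x$. By (\ref{C2}) and the Schwarz inequality, this term has norm $\|\cdot\|_{-1}$ at most $CN^{1/2}$.

The second term contributes at most $C\gamma N^2+o(N^2)$ to $\E\|\cR\|^2_{-1}$, by (\ref{E2}) and (\ref{H2}). The third obeys the same bound. The fourth equals
\[
-N^{-1}\sum_j\pa_j\zeta_0(x/N)F_j(x-\mathbf e_j)+O(N^{-2})\sum_j|F_j(x-\mathbf e_j)|,
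\]
and contributes $o(N^2)$ by Lemma \ref{L23}. The fifth contributes at most $C\E\phi_\mu^2=o(N^2)$.

Thus $\limsup N^{-2}\E\|\na w\|_2^2\le C\gamma$. Combine this with (\ref{F2}) and (\ref{H2}), and let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Let $X_N=[J_N,\phi^N(\cdot,0)]$ and $A_N(s)=d^2_\phi H^N(\phi^N(\cdot,-s))$. We differentiate the Langevin equation with respect to the noise, as in \cite[\S4]{cf2}. The Malliavin derivative of $X_N$ at $(y,-s)$ is $\sqrt2\,N^{-2}v(y,s)$, where
\[
\pa_sv+A_N(s)v=0\ \text{ in }Q_N\times(0,\infty),\qquad v(\cdot,0)=f(\cdot/N),\qquad v=0\text{ on }Q_N^c.
\]
Let $g\in C_c^\infty(D\times[0,\infty))$ and $g_N(x,s)=g(x/N,s/N^2)$. Let $\Gamma_N$ be the Wiener integral with Malliavin derivative $\sqrt2\,N^{-2}g_N$. It is a centered Gaussian variable whose variance tends to $2\iint g^2$. The Poincar\'e inequality on Wiener space \cite{nu}, applied for fixed $\theta$, gives
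\begin{equation}\label{I2}
\E\big(X_N-\E[X_N|\theta]-\Gamma_N\big)^2\ \le\ 2N^{-4}\,\E\int_0^\infty\|v-g_N\|_2^2\,ds .
\end{equation}

Put $\gamma_i(x,s)=N^{-1}\pa_ig(x/N,s/N^2)$ and $\tilde v=g_N+\sum_i\gamma_i\varphi_i$. We claim that
\begin{equation}\label{J2}
(\pa_s+A_N)\tilde v\ =\ N^{-2}\big(\pa_sg-\na\cdot\ah\na g\big)(x/N,s/N^2)+\cR,
\end{equation}
where $\cR$ is \emph{negligible}, in the sense that $N^{-2}\int\E\|\cR\|_{-1}^2\,ds\to0$. Only times $s=O(N^2)$ occur. Two kinds of terms are evidently negligible. One is $\na^*G$ with $\E\|G\|_2^2\to0$ uniformly in $s$. The other is $O(N^{-3})$ times a stationary field whose second moment is $o(N^2)$. We prove (\ref{J2}) in four steps.

(a) We have $\na\tilde v=\sum_i\gamma_i\Psi_i+G$, where $\E\|G\|_2^2=O(N^{-2})(1+\sum_i\E\varphi_i^2)\to0$. In particular $\E\|\na\tilde v\|_2^2$ is bounded.

(b) The support of $\tilde v$ is at distance of order $N$ from $Q_N^c$. By Hypothesis \ref{H}, the functions $A_N\tilde v$ and $\na^*\ba(\na\phi^N)\na\tilde v$ therefore differ only in terms with $r_{k+1}$ at least of order $N$. These are negligible by (\ref{C2}).

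(c) We may replace $\ba(\na\phi^N)\gamma_i\Psi_i$ by $\ba(\xi)\gamma_i\Psi_i$. To see this, fix the displacement between $e$ and $e'$, and choose $e'$ uniformly in the support of $\gamma_i$. By Lemma \ref{L24} and continuity, $\ba(\na\phi^N;e,e')-\ba(\xi;e,e')$ tends to $0$ in probability. It is bounded, and $|\Psi_i|^2$ is uniformly integrable, so its product with $\Psi_i(e')$ tends to $0$ in $L^2$. Now sum over displacements, using (\ref{E2}) and dominated convergence.

(d) By the first moment bound in (\ref{E2}), $\E\|\ba(\xi)\gamma_i\Psi_i-\gamma_iF_i\|_2^2=O(N^{-2})$. So, up to negligible terms, the left side of (\ref{J2}) is
\[
N^{-2}\pa_sg+\sum_i\gamma_i\big(\pa_s\varphi_i+\na^*F_i\big)-N^{-2}\sum_{i,j}(\pa_i\pa_jg)\,F_{i,j}(x-\mathbf e_j).
\]
By (\ref{G2}) the middle sum is $-\mu\sum_i\gamma_i\varphi_i$, which is negligible. In the last sum we may replace $F_{i,j}$ by $\lim\E F_{i,j}$, by Lemma \ref{L23} and dominated convergence in $s/N^2$. This proves (\ref{J2}).

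The energy inequality for $v-\tilde v$, together with (\ref{D2}), gives
\[
\int_0^\infty\|v-\tilde v\|_2^2\,ds\ \le\ CN^2\Big\{\|(v-\tilde v)(0)\|_2^2+\int_0^\infty\|(\pa_s+A_N)\tilde v\|_{-1}^2\,ds\Big\}.
\]
We use (\ref{J2}), Lemma \ref{L23} with $F=1$, and $\mu\E\varphi_i^2\to0$. It follows that the upper limit of (\ref{I2}) is at most
\begin{equation}\label{K2}
C\Big\{\|f-g(\cdot,0)\|_{L^2(D)}^2+\int_0^\infty\|\pa_sg-\na\cdot\ah\na g\|^2_{H^{-1}(D)}\,ds\Big\},
\end{equation}
with $C$ independent of $g$.

Let $\bar v$ solve $\pa_s\bar v=\na\cdot\ah\na\bar v$ in $D$, with initial data $f$ and zero boundary data. We can choose $g$ so that both (\ref{K2}) and $\iint(g-\bar v)^2$ are arbitrarily small. For this, truncate the eigenfunction expansion of $\bar v$, approximate each eigenfunction in $H^1_0(D)$ by a function in $C_c^\infty(D)$, and cut off at a large time. Finally $2\iint\bar v^2=\sigma^2(f)$, each value of $\theta$ has probability $1/2$, and $\Gamma_N$ is independent of $\theta$. The proposition follows.
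\end{proof}

\section{Proof of Theorem 1.2 and Theorem 1.3}
Both theorems follow from an exact representation of (\ref{H1}), which is proved in the next section.

\begin{lem}\label{L31}
Let $r_0$ be sufficiently large, depending only on $\la,\La$. There is $\ve_0>0$, depending only on $\la,\La,r_0$, with the following property. If (\ref{G1}) holds with $\ve\le\ve_0$, then there are functions $U_{k,x}$ satisfying Hypothesis \ref{H} such that, for all $Q,b,\theta$ and all $J:Q\to\R$,
\begin{equation}\label{A3}
Z(J)\ =\ \int e^{-H(\phi,J)}\prod_{x\in Q}d\phi(x).
\end{equation}
\end{lem}

Let $\E^J$ and $\Var^J$ refer to the probability measure proportional to $e^{-H(\phi,J)}d\phi$. Suppose that $X(\phi)$ is $C^1$ and $\|d_\phi X\|_{-1}\le M$ everywhere. By (\ref{D2}), the Brascamp-Lieb inequality \cite{bl} and the concentration inequality for uniformly log concave measures \cite{le} give
\begin{equation}\label{B3}
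\Var^JX\le\frac{M^2}{\la-\eta},\qquad\E^J\exp(X-\E^JX)\le\exp\Big(\frac{M^2}{2(\la-\eta)}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Differentiating the logarithm of (\ref{A3}) twice in the direction $v$, we obtain
\[
\Var_J[v,\phi]\ =\ \Var^JX-\E^Jd_J^2U(v,v),\qquad X=[v,\phi]-d_JU(v).
\]
By Lemma \ref{L21} the last expectation is at most $9\eta\|v\|_{-1}^2$ in absolute value, and $\|d_\phi X-v\|_{-1}\le3\eta\|v\|_{-1}$. Hence (\ref{B3}) gives $\Var^JX\le(1+3\eta)^2\|v\|_{-1}^2/(\la-\eta)$.

For the lower bound choose $w$ with $\|\na w\|_2=1$ and $[v,w]=\|v\|_{-1}$. Integration by parts gives
\[
\E^Jd_\phi X(w)=\E^J\big[(X-\E^JX)\,d_\phi H(w)\big],\qquad\E^J\big[d_\phi H(w)^2\big]=\E^Jd^2_\phi H(w,w)\le\La+\eta .
\]
By the Schwarz inequality, $\Var^JX\ge(1-3\eta)^2\|v\|^2_{-1}/(\La+\eta)$. The theorem follows on taking $r_0$ large, so that $\eta$ is small.
\end{proof}

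\begin{proof}[Proof of Theorem \ref{T2}]
Let $X=[J_N,\phi]$ and $Y=d_JU(\phi,0)(J_N)$. We have $\|J_N\|_2=O(N^{-1})$ and $\|J_N\|_{-1}=O(1)$. By Lemma \ref{L21}, $U(\phi,J_N)-U(\phi,0)-Y=O(N^{-2})$ uniformly in $\phi$. Differentiating (\ref{A3}) at $J=0$ gives $\langle[J_N,\phi]\rangle=\E^0(X-Y)$. Therefore
\[
\big\langle\exp\,[J_N,\phi-\langle\phi\rangle]\big\rangle\ =\ e^{O(N^{-2})}\ \E^0\exp\big\{(X-\E^0X)-(Y-\E^0Y)\big\}.
\]
Since $\|d_\phi Y\|_{-1}\le\eta\|J_N\|_2$, the variance of $Y$ tends to $0$ by (\ref{B3}). So by Proposition \ref{P} the exponent converges in law to a centered Gaussian with variance $\sigma^2(f)$. Its exponential is bounded in $L^2$, again by (\ref{B3}). This proves (\ref{E1}).

The quadratic form $\sigma^2$ determines $\ah$, so $\ah$ depends only on $V,\rho,u$. If $V$ is even and $u=0$, take $b_N=0$ and let $D$ be a disc centered at the origin. The measure is then invariant under the symmetries of $\Z^2$ which fix the origin. Hence so is $\ah$, which must be a multiple of the identity.
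\end{proof}

\section{Proof of Lemma 3.1}
Fix $\theta$, and call $x$ \emph{even} if $\theta+x_1+x_2=0$ modulo $2$. We shall attach functions of $(\phi,J)$ to subsets $Y\subset Q$. Such a function is called \emph{canonical} if three conditions hold. It does not depend on $Q$ or $b$. It is covariant under translations, with the corresponding change of $\theta$. It is unchanged when $\ve$ is added to $\phi$ at every site.

Let $H_k=H_0+\sum_{j<k}\sum_xU_{j,x}$. By induction on $k$ we construct functions $U_{j,x}$, $j<k$, satisfying Hypothesis \ref{H}, and $C^2$ functions $K_k(Y)$, $Y\subset Q$, with $K_k(\emptyset)=1$. They will satisfy
\begin{equation}\label{A4}
Z(J)\ =\ \int e^{-H_k}\sum_{Y\subset Q}K_k(Y)\ d\phi,
\end{equation}
and have the following properties.
\begin{itemize}
\item[(K1)] $\|K_k(Y)\|\le\del_k^{|Y|}$, and $K_k(Y)$ depends only on the variables within distance $r_k$ of $Y$.
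\item[(K2)] $K_k(Y\cup Y')=K_k(Y)K_k(Y')$ if $\dist(Y,Y')>r_k$.
\item[(K3)] $K_k(Y)$ is canonical if $\dist(Y,Q^c)>r_k$.
\end{itemize}
This suffices. For fixed $Q$, the sum in (\ref{A4}) differs from $1$ by at most $(1+\del_k)^{|Q|}-1$, and $H_k\to H$ uniformly. So (\ref{A3}) follows on letting $k\to\infty$. Note that Lemma \ref{L21} and (\ref{D2}) apply to each $H_k$.

For a kernel $p(s,\phi,J)$ and a measure $m$ on $\R$, define $\|p\|_m$ by (\ref{A2}) with $\sup|\cdot|$ replaced by $\sup\int|\cdot|\,m(ds)$. No derivatives in $s$ are taken. The Leibniz rule gives
\begin{equation}\label{B4}
\Big\|\int F(s,\phi,J)\prod_ip_i(s_i,\phi,J)\,m_i(ds_i)\Big\|\ \le\ \|F\|\prod_i\|p_i\|_{m_i},
\end{equation}
where the suprema in $\|F\|$ are also over $s$. The same holds for the norm $\|\cdot\|_J$, defined by (\ref{A2}) with derivatives in $J$ only.

\begin{lem}\label{L41}
If $r_0\ge10$ and $\ve$ is small, depending on $\la,\La,r_0$, then there are functions $K_0(Y)$ satisfying (\ref{A4}) and (K1)--(K3).
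\end{lem}
\begin{proof}
Let $p_x(s)$ be the conditional density of $\phi(x)$ under $e^{-H_0}d\phi$. It depends on $J(x)$ and on $\phi$ at the four neighbors of $x$. Sites of one parity are conditionally independent given the others.

Assign each edge meeting $Q$ to its even endpoint if that lies in $Q$, and otherwise to its odd endpoint. Let $w_x$ be the product of $\exp(V_0-V)$ over the edges assigned to $x$, regarded as a function of $s=\phi(x)$. Put
\[
\nu_x(ds)=w_x(s)\rho(ds)-ds,\qquad k_x=\int p_x(s)\,\nu_x(ds).
\]
For odd $x$ the measure $\nu_x$ does not depend on $\phi$ in $Q$. By (\ref{G1}) we have $|w_x-1|\le C\ve$, and $|\int g\,d\rho-\int g\,ds|\le\ve\int|g'|\,ds$ for integrable $C^1$ functions $g$. We apply this to $p_x$ and its first two derivatives in $J(x)$. If $p_x$ has mean $\bar s$ and variance $\varsigma^2$, these derivatives are $(s-\bar s)p_x$ and $((s-\bar s)^2-\varsigma^2)p_x$. Lemma \ref{LA} then gives
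\begin{equation}\label{C4}
\|k_x\|_J\le C\ve,\qquad\|p_x\|_{2\rho+ds}\le C .
\end{equation}

We make three successive integrations. First, summing over the even sites gives
\[
Z(J)=\int e^{-H_0}\prod_{x\ \rm even}(1+k_x)\,d\phi(x)\prod_{y\ \rm odd}\big\{d\phi(y)+\nu_y(d\phi(y))\big\}.
\]
Expand both products. The terms are indexed by sets $Y=Y_{\rm e}\cup Y_{\rm o}\subset Q$, where $Y_{\rm e}$ is the set of even sites at which $k_x$ is chosen, and $Y_{\rm o}$ is the set of odd sites at which $\nu_y$ is chosen.

Second, let $S$ consist of $Y_{\rm o}$ and the neighbors in $Q$ of $Y_{\rm e}$. Put $m_y=\nu_y$ for $y\in Y_{\rm o}$, and let $m_y$ be Lebesgue measure otherwise. The term indexed by $Y$ equals $\int e^{-H_0}K'(Y)\,d\phi$, where
\[
K'(Y)\ =\ \int\prod_{x\in Y_{\rm e}}k_x\ \prod_{y\in S}p_y(s_y)\,m_y(ds_y),
\]
and $k_x$ is evaluated at $\phi(y)=s_y$. A site $y\in Y_{\rm o}$ which is not adjacent to $Y_{\rm e}$ contributes the factor $k_y$. At most $4|Y_{\rm e}|$ sites of $Y_{\rm o}$ are adjacent to $Y_{\rm e}$. So there are at least $|Y|/5$ small factors, and (\ref{B4}), (\ref{C4}) give $\|K'(Y)\|_J\le(C\ve^{1/5})^{|Y|}$.

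Third, $K'(Y)$ depends on $\phi$ only through the set $S'$ of neighbors in $Q$ of $S$. These are even sites, and $|S'|\le16|Y|$. Define
\[
K_0(Y)\ =\ \int K'(Y)\big|_{\phi=s\text{ on }S'}\ \prod_{x\in S'}p_x(s_x)\,ds_x .
\]
This is a conditional expectation of $K'(Y)$, so (\ref{A4}) holds with $k=0$. All dependence on $\phi$ is now through the kernels $p_x$. Hence $K_0(Y)$ is $C^2$, and (\ref{B4}) gives $\|K_0(Y)\|\le(C\ve^{1/5})^{|Y|}$. This is at most $\del_0^{|Y|}$ for small $\ve$.

The construction involves only sites within distance $3$ of $Y$, which gives the rest of (K1), and (K2). Adding $\ve$ to $\phi$ translates $p_x$ and $w_x$ by $\ve$, and $\rho$ has period $\ve$. This gives (K3).
\end{proof}

Assume now that stage $k$ has been constructed, and write $r=r_k$, $R=R_k$, $\del=\del_k$. If $\dist(x,Q^c)>R$, then $K_k(\{x\})$ is canonical, and we define its average
\[
\bar K_x(\phi,J)\ =\ \frac1\ve\int_0^\ve K_k(\{x\})(\phi+s,J)\,ds .
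\]
This function is unchanged when any constant is added to $\phi$. The next lemma says that an isolated factor $K_k(\{x\})$ may be replaced by $\bar K_x$, up to a very small error. It is the only place in this section where the dimension matters.

\begin{lem}\label{L42}
Let $r_0$ be large and $\ve$ small, depending only on $\la,\La$, and let $\dist(x,Q^c)>R$. There is a canonical function $\hat K_x$, depending only on the variables in $B_{R/2}(x)$, such that $\|\hat K_x-\bar K_x\|\le\del^2$ and
\begin{equation}\label{D4}
\int e^{-H_k}K_k(\{x\})\,G\ d\phi\ =\ \int e^{-H_k}\hat K_x\,G\ d\phi
\end{equation}
for every bounded $G$ which does not depend on $\phi$ in $B_{R/4}(x)$.
\end{lem}
\begin{proof}
Let $n$ be the largest integer with $2\cdot4^nr\le R/4$. Since $R=r^{3/2}/4$, for large $r_0$ we have $\frac14\log_4r\le n-2\le R$. Define spin waves
\[
a_i(y)=\min\Big\{1,\ \Big(2-\frac{|y-x|}{4^ir}\Big)_+\Big\},\qquad1\le i\le n .
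\]
Each $a_i$ equals $1$ on $B_r(x)$ and vanishes outside $B_{R/4}(x)$. Because the dimension is $2$, we have $c\le\|\na a_i\|_2^2\le C$. On any ball of radius $r$ at most one $a_i$ is nonconstant.

Consider a term $U_{j,y}$ of $H_k$ which involves $\phi$ in $B_{R/4}(x)$. Then $\dist(y,Q^c)>R/2>R_j$, so Hypothesis \ref{H}(ii) applies to it. It therefore depends only on differences of $\phi$ within a ball of radius $r$. The term $[J,\phi]$ is linear. We conclude that
\[
H_k\Big(\phi+\sum_it_ia_i,J\Big)-H_k(\phi,J)\ =\ \sum_if_i(t_i),
\]
where $f_i(t)=H_k(\phi+ta_i,J)-H_k(\phi,J)$. Thus if we condition on $\phi$ modulo the span of the $a_i$, the coordinates $t_i$ are independent, with densities $p_i=e^{-f_i}/\int e^{-f_i}$. Let $\hat K_x$ be the conditional expectation of $K_k(\{x\})$, that is
\begin{equation}\label{E4}
\hat K_x(\phi,J)\ =\ \int K_k(\{x\})(\phi+t_1+\dots+t_n,J)\prod_ip_i(t_i)\,dt_i .
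\end{equation}
Then (\ref{D4}) holds. The $p_i$ depend only on $J$ and on differences of $\phi$ in $B_{R/2}(x)$, and they do not depend on $Q$ or $b$. Hence $\hat K_x$ is canonical and has the stated locality.

By (\ref{D2}) we have $c\le f_i''\le C$. Each row of the Hessian of $H_k$ in the variables $(\phi,J)$ has absolute sum at most $C$. Also $f_i'$ depends on at most $CR^2$ variables. Lemma \ref{LA} therefore gives
\[
\int|p_i'(t)|\,dt\le C,\qquad\|p_i\|_{dt}\le CR^4 .
\]
Let $\pi_i$ be the law of $t_i$ modulo $\ve$, minus the uniform probability measure on $\R/\ve\Z$. A periodic function $g$ of mean zero has a primitive bounded by $\ve\sup|g|$. Integrating by parts, we see that $\pi_i$ has total variation at most $C_1\ve$, with $C_1$ depending only on $\la,\La$.

The convolution of $\pi_i$ with the uniform measure is zero. So (\ref{E4}) gives
\[
\hat K_x-\bar K_x\ =\ \int_{\R/\ve\Z}K_k(\{x\})(\phi+s,J)\ (\pi_1*\dots*\pi_n)(ds).
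\]
In a derivative of order at most $2$, at least $n-2$ of the factors $\pi_i$ are not differentiated. Hence, if $C_1\ve\le4^{-144}$,
\[
\|\hat K_x-\bar K_x\|\ \le\ Cn^2R^8(C_1\ve)^{n-2}\,\del\ \le\ Cr^{15}\,r^{-36}\,\del\ \le\ \del^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{L31}]
We pass from $k$ to $k+1$ in three steps.

\emph{Averaging.} Call $x\in Y$ \emph{free} if its distance from $(Y\setminus\{x\})\cup Q^c$ exceeds $R$. Let $Y_{\rm f}$ be the set of free points of $Y$, and put
\[
\hat K(Y)\ =\ K_k(Y\setminus Y_{\rm f})\prod_{x\in Y_{\rm f}}\hat K_x .
\]
By (K2), $K_k(Y)$ is the same product with $K_k(\{x\})$ in place of $\hat K_x$. We apply (\ref{D4}) to the free points one at a time. This is permitted, since all the other factors depend only on sites at distance more than $R/2$ from $x$. Thus (\ref{A4}) holds with $\hat K$ in place of $K_k$. Moreover $\|\hat K(Y)\|\le(2\del)^{|Y|}$, and $\hat K$ factorizes over sets at distance more than $R$.

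\emph{Extraction.} Define
\[
U_{k,x}=-\bar K_x\ \text{ if }\dist(x,Q^c)>R,\qquad U_{k,x}=-K_k(\{x\})\ \text{ otherwise}.
\]
These functions satisfy Hypothesis \ref{H}. In both cases $\|\hat K(\{x\})+U_{k,x}\|\le\del^2$, by Lemma \ref{L42}. We have $e^{-H_k}=e^{-H_{k+1}}\prod_x\{1+(e^{U_{k,x}}-1)\}$. Expanding the product gives
\[
Z(J)=\int e^{-H_{k+1}}\sum_Y\tilde K(Y)\,d\phi,\qquad\tilde K(Y)=\sum_{Y_1\cup Y_2=Y}\hat K(Y_1)\prod_{x\in Y_2}\big(e^{U_{k,x}}-1\big),
\]
where $Y_1,Y_2$ may overlap. The function $\tilde K$ also factorizes over sets at distance more than $R$. For a single point, $\tilde K(\{x\})=(1+\hat K(\{x\}))e^{U_{k,x}}-1$, and the terms of first order cancel. Hence
\begin{equation}\label{F4}
\|\tilde K(Y)\|\le(5\del)^{|Y|},\qquad\|\tilde K(\{x\})\|\le3\del^2 .
\end{equation}

\emph{Thinning.} Join two points of $Y$ if their distance is at most $R$. For each connected component $X$ we choose a subset $X^*$ such that every point of $X$ is within $R$ of $X^*$. If $|X|=1$ we take $X^*=X$. If $|X|\ge2$ we color a spanning tree of $X$ with two colors and take a smallest color class, so that $|X^*|\le|X|/2$. We make these choices once for each translation class of finite connected sets in $\Z^2$. Let $Y^*$ be the union of the sets $X^*$, and define
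\[
K_{k+1}(Y')\ =\ \sum_{Y\subset Q:\ Y^*=Y'}\tilde K(Y).
\]
Then (\ref{A4}) holds at stage $k+1$.

Let $M=r^3$, which bounds the number of sites in a ball of radius $R$. Since $5M\del\le1$, the bounds (\ref{F4}) give for every component $X$,
\[
\|\tilde K(X)\|\ \le\ M^{-|X|}(5M\del)^{2|X^*|}.
\]
Every $Y$ with $Y^*=Y'$ lies in the $R$ neighborhood of $Y'$, which has at most $M|Y'|$ sites. Therefore, for large $r_0$,
\[
\|K_{k+1}(Y')\|\ \le\ (1+1/M)^{M|Y'|}(5M\del)^{2|Y'|}\ \le\ \big(25e\,r^{-34}\big)^{|Y'|}\ \le\ \del_{k+1}^{|Y'|},
\]
since $\del_{k+1}=r^{-30}$. Also $K_{k+1}(Y')$ depends only on sites within distance $2R<r_{k+1}$ of $Y'$. This proves (K1).

Suppose that $\dist(Y_1',Y_2')>r_{k+1}=4R$. The sets $Y$ with $Y^*=Y_1'\cup Y_2'$ are then exactly the unions $Y_1\cup Y_2$ with $Y_i^*=Y_i'$, and any such $Y_1,Y_2$ are at distance more than $2R$. This proves (K2).

Finally suppose that $\dist(Y',Q^c)>4R$. Every $Y\subset\Z^2$ with $Y^*=Y'$ is then at distance more than $3R$ from $Q^c$. So every factor in $\tilde K(Y)$ is canonical, and (K3) holds.

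The conditions imposed on $r_0$ and $\ve$ do not depend on $k$, $Q$ or $b$. This completes the induction.
\end{proof}

\section{Proof of Theorem 1.1}
Extend $W$ to $\R$ by linear interpolation, and let $W_0=W*\chi$ with $\chi(s)=(1-|s|)_+$. Denote the second difference in (\ref{B1}) by $c_n$. Then
\[
W_0''(s)=\sum_nc_n\chi(s-n),
\]
so $W_0$ is $C^2$ and $\beta\le W_0''\le\kappa\beta$. For $0\le t\le1$ we have
\[
0\ \le\ W(s+t)+W(s-t)-2W(s)\ =\ \sum_nc_n\,(t-|s-n|)_+\ \le\ \kappa\beta .
\]
Hence $|W-W_0|\le\kappa\beta$. Now put
\[
\ve=\sqrt\beta,\qquad V(s)=W(s/\ve),\qquad V_0(s)=W_0(s/\ve),
\]
and let $\rho$ be $\ve$ times counting measure on $\ve\Z$. If $\beta\le\kappa^{-2}$, then (\ref{G1}) holds with $\la=1$ and $\La=\kappa$. The field $\phi=\ve h$ has the distribution defined by (\ref{H1}), with boundary condition $\ve b$. Take $\beta_0=\min\{\kappa^{-2},\ve_0^2\}$. Theorem \ref{T3} then gives (\ref{F1}). Theorem \ref{T2} gives (\ref{E1}), where $\ah$ is $\beta$ times the matrix for $\phi$ at slope $\ve u$. \qed

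\appendix
\section{Densities with Convex Potential}
\begin{lem}\label{LA}
Let $f(s,z)$ be a $C^2$ function of $s\in\R$ and finitely many variables $z_\alpha$. Suppose that $\pa_s^2f\ge1/M$ and that all second partial derivatives of $f$ are bounded by $M$. Let $s_0(z)$ minimize $f(\cdot,z)$, and let $p=e^{-f}/\int e^{-f}ds$. Then
\[
p+|\pa_sp|+|\pa_\alpha p|+|\pa_\alpha\pa_{\alpha'}p|\ \le\ Ce^{-c(s-s_0)^2},
\]
where $C,c$ depend only on $M$. Suppose further that $\pa_sf$ depends on at most $\ell\ge1$ of the $z_\alpha$. Then $\|p\|_m\le C\ell^2$ for every measure $m$ which gives mass at most $5$ to each unit interval.
\end{lem}
\begin{proof}
We have $(s-s_0)^2/2M\le f(s,z)-f(s_0,z)\le M(s-s_0)^2/2$ and $|\pa_sf|\le M|s-s_0|$. This bounds $p$ and $\pa_sp$. Let $\tilde g=g-\int gp\,ds$, and denote derivatives of $f$ in $z$ by subscripts. Then
\[
\pa_\alpha p=-\tilde f_\alpha\,p,\qquad\pa_\alpha\pa_{\alpha'}p=\Big(\tilde f_\alpha\tilde f_{\alpha'}-\int\tilde f_\alpha\tilde f_{\alpha'}\,p\,ds-\tilde f_{\alpha\alpha'}\Big)p .
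\]
Since $f_\alpha$ is Lipschitz in $s$, we have $|\tilde f_\alpha|\le C(1+|s-s_0|)$. Also $|\tilde f_{\alpha\alpha'}|\le2M$. This proves the pointwise bound. The last assertion follows because $p$ is determined by $\pa_sf$.
\end{proof}

\end{document}
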